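\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\V}{\mathfrak{V}}
\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Map}{\operatorname{Map}}

\title{Deformation Classes of Vector Bundles\\ on Toric Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify vector bundles of rank $r>n$ on a projective variety of dimension $n$ up to
deformation: the only invariant is the class in $K$-theory modulo algebraic equivalence. On a
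smooth projective toric variety $X$, for instance on $\mathbb{P}_n$, the stack of bundles of
rank $r>n$ with given Chern classes is therefore connected. Over $\mathbb{C}$ we prove that the
map from the stack of rank $r$ bundles to $\Map(X,BU(r))$ is $(2r-2n-1)$-connected. In this
range, the Atiyah--Bott theorem for curves thus holds for toric varieties of any dimension. As an
application, every bundle on $X$ whose rank exceeds a bound depending only on the fan is
deformation equivalent to an equivariant one.
\end{abstract}

\section{Introduction}

Klyachko \cite{Kly} described the equivariant vector bundles on a toric variety by linear
algebra, and Perling \cite{Per} extended this description to coherent sheaves and used it to
construct resolutions of Euler type. One purpose of this theory is to get hold of the moduli of
\emph{all} bundles, in which the equivariant ones are the torus fixed points (see \cite{Kool}).
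In higher dimension these moduli are locally very complicated; already those of equivariant
bundles have arbitrary singularities \cite{Payne,Nod}. The aim of this paper is to show that
their global topology is nevertheless simple as soon as the rank exceeds the dimension.

Let $X$ be a projective variety of dimension $n$ over an algebraically closed field $k$, and let
$\V_r$ be the stack of vector bundles of rank $r$ on $X$, with no stability condition imposed.
Two bundles are \emph{deformation equivalent} if they lie in the same connected component of
$\V_r$, that is, if they are joined by a finite chain of families of vector bundles over
connected bases. Our results are the following.

\begin{enumerate}[(A)]
\item For $r>n$, the connected components of $\V_r$ correspond bijectively to the classes of
rank $r$ in $K_0(X)$ modulo algebraic equivalence (Theorem \ref{components}).
\item If $X$ is smooth and toric, two bundles of rank $r>n$ are deformation equivalent if and
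only if they have the same Chern classes (Theorem \ref{toriccomponents}).
\item If moreover $k=\mathbb{C}$, the natural map from the homotopy type of $\V_r$ to
$\Map(X,BU(r))$ is $(2r-2n-1)$-connected (Theorem \ref{homotopy}). In particular, in degrees up
to $2r-2n-2$ the rational cohomology of each component is freely generated by tautological
classes.
\item If $X$ is smooth and toric, there is an explicit $r_0$, independent of the Chern classes,
such that every bundle of rank $r\geq r_0$ is deformation equivalent to an equivariant bundle
(Theorem \ref{equivariant}).
\end{enumerate}

For a smooth projective curve the map in (C) is a weak equivalence, by Atiyah and Bott
\cite{AB}. Their proof rests on the fact that the holomorphic structures on a smooth bundle form
an affine space, which fails from dimension two on. Deformation equivalence of rank two bundles
on $\mathbb{P}_2$ was studied by Str{\o}mme \cite{Str}; see also \cite{AKW}. In arbitrary
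dimension, the closest results known to us are those obtained \emph{after group completion}.
These belong to the semi-topological $K$-theory of Friedlander and Walker \cite{FW}, which was
compared with topological $K$-theory in \cite{FHW} and related to the stack of perfect complexes
by Blanc \cite{Blanc} and Gross \cite{Gross}. The group completed statements in Sections
\ref{completion} and \ref{toric} are versions of these results, and we include short proofs.
Group completion allows one to add bundles of uncontrolled rank, so it says nothing about a fixed
rank. What is new here is the stabilization theorem \ref{stabilization}, which removes the added
summands again.

On an affine variety, summands are removed by general position arguments going back to Serre and
Bass. On a projective variety these only allow us to divide by very negative line bundles, and
this changes the Chern classes. The basic idea is to use instead a sequence of Euler type
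\[
0\longrightarrow K\longrightarrow P=\bigoplus_{i=0}^n\OO(-d_i)\longrightarrow\OO
\longrightarrow0
\]
and to regard $(F\oplus K)/P$ as a substitute for ``$F$ minus $\OO$''. If the $d_i$ are equal,
there are no nonzero maps from $P$ to $K$, and one only reaches ranks of about $2n$. If the $d_i$
increase quickly, each summand of $P$ maps to the Koszul relations among the earlier ones. These
relations degenerate along a flag of subvarieties, and the loss on each stratum is made up for by
its codimension.

Statement (B) is false for $r=n-1$, because of the Atiyah--Rees invariant of rank two bundles on
$\mathbb{P}_3$ \cite{AR}. We do not decide the case $r=n$. Our families are allowed to pass
through unstable bundles, and we make no claim about moduli spaces of stable bundles.

{\bf Plan of the paper:}
Section \ref{basic} fixes notation. In Section \ref{prelim} we list the properties of homotopy
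classes of families which we use. Section \ref{euler} contains the general position estimate,
and Section \ref{stab} the stabilization theorem. In Section \ref{toric} we specialize to toric
varieties, and in Section \ref{application} we give the application to equivariant bundles.

\section{Basic Facts}\label{basic}

Throughout, $X$ is an integral projective variety of dimension $n\geq1$ over $k$, with a very
ample line bundle $\OO(1)$, and $K_0(X)$ is the Grothendieck group of vector bundles. We write
$E|_x$ for the fibre of a bundle at a closed point. By a \emph{stack} we mean an algebraic stack
locally of finite type over $k$ with affine diagonal; $\V_r$ is an example. We put
$\V=\coprod_{r\geq0}\V_r$.

Let $U\subset\V$ be a quasi-compact open substack, $\sh{E}$ the universal bundle on $X\times U$
and $\pi:X\times U\to U$ the projection. The bundles in $U$ form a bounded family. Hence there is
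a $d\geq1$ such that for every $m\geq d$ and every $E$ in $U$, the bundle $E(m)$ is globally
generated and has no higher cohomology. We call such a $d$ \emph{adapted} to $U$. For $m\geq d$
the sheaf $\pi_*\sh{E}(m)$ is locally free and commutes with base change.

For a smooth projective toric variety $X$ we need the following standard facts.
\begin{itemize}
\item Every coherent sheaf comes from a finitely generated graded module over the homogeneous
coordinate ring (\cite{Cox}, \cite[\S4]{Per}). By Hilbert's syzygy theorem, $K_0(X)$ is
therefore generated by line bundles.
\item Every line bundle has an equivariant structure. A globally generated line bundle is
generated by one eigensection for each maximal cone of the fan \cite[\S3.4]{Fulton}.
\item $X$ is paved by affine spaces. So for $k=\mathbb{C}$ the map $K_0(X)\to K^0(X)$ to
topological $K$-theory is an isomorphism of free abelian groups, and $K^1(X)=0$.
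\end{itemize}

\section{Preliminaries on Homotopy Classes of Families}\label{prelim}

A stack $\mathfrak{X}$ over $\mathbb{C}$ has a homotopy type $|\mathfrak{X}|$. It is represented
by the fat realization of the simplicial space of complex points of the \v{C}ech nerve of a
smooth atlas (see \cite{Noohi,Blanc}). We treat two situations at once.

\begin{definition}
We fix an integer $a\geq0$ and a set-valued functor $h$ on stacks in one of the following ways.
\begin{enumerate}[(I)]
\item The field $k$ is arbitrary, $a=0$, and $h(\mathfrak{X})$ is the set of connected
components of $\mathfrak{X}$.
\item The field is $\mathbb{C}$, $Y$ is a finite connected CW complex of dimension $a$, and
$h(\mathfrak{X})=[Y,|\mathfrak{X}|]$ is the set of free homotopy classes.
\end{enumerate}
\end{definition}

In both cases $h$ preserves finite products and disjoint unions, and isomorphic morphisms induce
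the same map. We denote a morphism and the map it induces by the same letter. The set
$h(\coprod_mBGL_m)$ is $\mathbb{N}$ in case (I). In case (II) it is the set of isomorphism
classes of complex vector bundles on $Y$.

\begin{lemma}\label{h}
\begin{enumerate}[(i)]
\item $h(\mathfrak{X})$ is the direct limit of the sets $h(U)$, where $U$ runs through the
quasi-compact open substacks of $\mathfrak{X}$.
\item Let $W\to U$ be a vector bundle over a stack, and let $W^\circ\subset W$ be an open
substack whose complement has codimension at least $c\geq1$ in every fibre. Then
$h(W^\circ)\to h(U)$ is bijective if $a\leq2c-2$ and surjective if $a\leq2c-1$. In particular,
$h(W)=h(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider case (I). Two points of a connected component are joined by a finite chain of
irreducible components, which gives (i). The map in (ii) is open and surjective with irreducible
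fibres, so it is bijective on connected components.

In case (II) fix an atlas. The spaces $|U|$ then form a directed open cover of $|\mathfrak{X}|$,
and (i) follows because $Y$ and $Y\times[0,1]$ are compact. For (ii), pull back an atlas of $U$ to
$W^\circ$. In each simplicial degree we obtain the projection of an open subset of a vector
bundle. This is a Serre microfibration, and its fibres are $(2c-2)$-connected by general position.
A Serre microfibration with $m$-connected fibres is an $(m+1)$-connected map
\cite[Proposition 2.6]{GRW}. A levelwise $(2c-1)$-connected map of semi-simplicial spaces has a
$(2c-1)$-connected realization \cite[Lemma 2.4]{ERW}. So $|W^\circ|\to|U|$ is
$(2c-1)$-connected, which implies the claim.
\end{proof}

\section{Sequences of Euler Type}\label{euler}

Choose general sections $\ell_0,\dots,\ell_n$ of $\OO(1)$. The closed sets
\[
Z_j=\{\ell_0=\dots=\ell_{j-1}=0\},\qquad X=Z_0\supset Z_1\supset\dots\supset Z_{n+1}=\emptyset,
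\]
satisfy $\dim Z_j\leq n-j$. Given $d\geq1$, we put
\[
d_i=2^id,\qquad f_i=\ell_i^{d_i},\qquad P=\bigoplus_{i=0}^n\OO(-d_i)\,e_i .
\]
The map $f=(f_0,\dots,f_n):P\to\OO$ is surjective, and its kernel $K$ is a bundle of rank $n$.

\begin{lemma}\label{koszul}
Let $x\in Z_j\setminus Z_{j+1}$ and $j<i\leq n$. The images at $x$ of the homomorphisms
$\OO(-d_i)\to K$ span a subspace of $K|_x$ of dimension at least $i-1$.
\end{lemma}

\begin{proof}
For each of the $i-1$ indices $b<i$ with $b\neq j$ we have the Koszul relation
\[
f_je_b-f_be_j:\OO(-d_b-d_j)\longrightarrow K.
\]
These relations are linearly independent at $x$, because $f_j(x)\neq0$. Since
$d_b+d_j\leq d_i$, there is a homomorphism $\OO(-d_i)\to\OO(-d_b-d_j)$ which does not vanish at
$x$.
\end{proof}

Next we degenerate $P$ to $K\oplus\OO$. For $t\in\mathbb{A}^1$ let
\[
P_t=\ker\big((f,-t):P\oplus\OO\longrightarrow\OO\big),\qquad
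\lambda_t:P\longrightarrow P_t,\quad p\mapsto(tp,f(p)).
\]
The $P_t$ form a vector bundle of rank $n+1$ on $X\times\mathbb{A}^1$ which contains
$K=K\oplus0$ as a subbundle. We have $P_0=K\oplus\OO$, and $\lambda_1$ is an isomorphism.

We call a homomorphism of vector bundles \emph{degenerate} if it fails to be injective on some
fibre. As $X$ is proper, this is a closed condition in families.

\begin{proposition}\label{codim}
Let $r>n$. Let $E$ and $F$ be bundles of ranks $r$ and $r+1$ such that $E(d)$ and $F(d)$ are
globally generated.
\begin{enumerate}[(i)]
\item The degenerate homomorphisms have codimension at least $r-n$ in $\Hom(P,F\oplus K)$.
\item For each $t\in k$, the pairs $(u,\varphi)$ for which
$u+\lambda_t\varphi:P\to E\oplus P_t$ is degenerate have codimension at least $r-n$ in
$\Hom(P,E\oplus K)\oplus\End(P)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V_0,\dots,V_n$ be subspaces of a vector space. A tuple $(v_i)\in\prod V_i$ is linearly
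dependent only if some $v_i$ lies in the span of its $i$ predecessors. So the dependent tuples
have codimension at least $\min_i(\dim V_i-i)$.

Fix $x\in Z_j\setminus Z_{j+1}$ and a basis of $\OO(1)|_x$. In both cases the parameter space is
a direct sum of $n+1$ vector spaces, one for each summand of $P$. Evaluation at $x$ maps it
linearly onto a product $\prod V_i$, where $V_i$ is the space of possible images of $e_i$.

In case (i), $V_i$ contains $F|_x$. Together with Lemma \ref{koszul} this gives
\[
\dim V_i\geq r+1\quad(i\leq j),\qquad \dim V_i\geq r+i\quad(i>j).
\]
In case (ii), $V_i$ contains $E|_x$ and, for $i>j$, the subspace of $K|_x$ from Lemma
\ref{koszul}. For $i\geq j$ it also contains $\lambda_t(e_j)$, because $\OO(d_i-d_j)$ is globally
generated. The last coordinate of this vector is $f_j(x)\neq0$, so it does not lie in
$E|_x\oplus K|_x$. Hence
\[
\dim V_i\geq r\quad(i\leq j),\qquad \dim V_i\geq r+i\quad(i>j).
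\]
In both cases $\dim V_i-i\geq r-j$ for all $i$. So the parameters which are degenerate at $x$ have
codimension at least $r-j$. Letting $x$ vary, those which are degenerate at some point of
$Z_j\setminus Z_{j+1}$ have codimension at least $(r-j)-(n-j)=r-n$.
\end{proof}

\section{Stabilization}\label{stab}

\subsection{Removing a Trivial Summand}

Let $r>n$. We apply the two constructions of Proposition \ref{codim} in families.

\begin{definition}
Let $U'\subset\V_{r+1}$ be quasi-compact and open, and let $d$ be adapted to $U'$. We denote by
$S(U')$ the stack of pairs $(F,v)$, where $F$ is in $U'$ and $v:P\to F\oplus K$ is nondegenerate.
It comes with morphisms
\[
p':S(U')\to U',\quad(F,v)\mapsto F,\qquad\quad
q':S(U')\to\V_r,\quad(F,v)\mapsto\operatorname{coker}v.
\]
Let $U\subset\V_r$ be quasi-compact and open, and let $d$ be adapted to $U$. We denote by $H(U)$
the stack of tuples $(E,t,u,\varphi)$, where $E$ is in $U$, $t\in\mathbb{A}^1$,
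$u\in\Hom(P,E\oplus K)$, $\varphi\in\End(P)$, and $u+\lambda_t\varphi$ is nondegenerate. It comes
with morphisms
\[
p:H(U)\to U,\qquad q:H(U)\to\V_r,
\]
which send a tuple to $E$ and to $\operatorname{coker}(u+\lambda_t\varphi)$, respectively. Let
$H_0(U)\subset H(U)$ be the locus $t=0$.
\end{definition}

Because $d$ is adapted, each of $S(U')$, $H(U)$ and $H_0(U)$ is open in a vector bundle over $U'$
or $U$. By Proposition \ref{codim}, Lemma \ref{h} (ii) applies to all three with $c=r-n$.

\begin{lemma}\label{pq}
If $a\leq2(r-n)-2$, then $p$ and $q$ induce the same map $h(H(U))\to h(\V_r)$.
\end{lemma}

\begin{proof}
The morphism $p$ has the section $\sigma(E)=(E,1,0,\operatorname{id})$. Since $\lambda_1$ is an
isomorphism, $q\sigma$ is isomorphic to the inclusion $U\subset\V_r$. The map
$p:h(H(U))\to h(U)$ is bijective, so $\sigma$ is its inverse. Thus $q(z)=q\sigma p(z)=p(z)$ in
$h(\V_r)$ for every $z\in h(H(U))$.
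\end{proof}

\begin{theorem}\label{stabilization}
Let $r>n$ and let $s:\V_r\to\V_{r+1}$ be the morphism $E\mapsto E\oplus\OO$. Then
$s:h(\V_r)\to h(\V_{r+1})$ is bijective if $a\leq2(r-n)-2$, and surjective if $a\leq2(r-n)-1$.
\end{theorem}

\begin{proof}
\emph{Injectivity.} Let $a\leq2(r-n)-2$, and let $y_1,y_2\in h(\V_r)$ have the same image. By
Lemma \ref{h} (i) there are quasi-compact open substacks $U\subset\V_r$ and $U'\subset\V_{r+1}$
with $s(U)\subset U'$, and representatives $y_1,y_2\in h(U)$, such that $s(y_1)=s(y_2)$ holds in
$h(U')$. Only now do we choose $d$, adapted to both $U$ and $U'$.

The identification $E\oplus P_0=(E\oplus\OO)\oplus K$ gives a morphism
\[
\iota:H_0(U)\to S(U'),\qquad(E,0,u,\varphi)\mapsto(E\oplus\OO,\ u+\lambda_0\varphi),
\]
with $p'\iota=sp$ and $q'\iota=q$. Lift $y_1,y_2$ to $z_1,z_2\in h(H_0(U))$. Then
$p'\iota(z_1)=p'\iota(z_2)$ in $h(U')$. As $p'$ is injective on $h(S(U'))$, we get
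$\iota(z_1)=\iota(z_2)$. Lemma \ref{pq} now gives the following equalities in $h(\V_r)$:
\[
y_1=q(z_1)=q'\iota(z_1)=q'\iota(z_2)=q(z_2)=y_2 .
\]

\emph{Surjectivity.} Let $a\leq2(r-n)-1$. Represent a given element of $h(\V_{r+1})$ by
$y\in h(U')$ with $U'$ quasi-compact and open. Choose $d$ adapted to $U'$ and lift $y$ to
$z\in h(S(U'))$. We use the stack $H(U')$, formed in rank $r+1$, and the morphism
\[
\kappa:S(U')\to H(U'),\qquad(F,v)\mapsto(F,0,v,0).
\]
It satisfies $p\kappa=p'$. The cokernel of $(v,0):P\to(F\oplus K)\oplus\OO$ is
$\operatorname{coker}v\oplus\OO$, so $q\kappa=sq'$. Since $a\leq2(r+1-n)-2$, Lemma \ref{pq}
applies in rank $r+1$, and $s(q'(z))=q\kappa(z)=p\kappa(z)=y$.
\end{proof}

\subsection{The Group Completion}\label{completion}

The direct sum makes $h(\V)=\coprod_rh(\V_r)$ a commutative monoid. Let $G$ be its Grothendieck
group and $G_r\subset G$ the set of elements of rank $r$.

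Let $U$ be a stack and $y\in h(U)$. A vector bundle $\sh{F}$ on $X\times U$ defines a morphism
$U\to\V$, and we write $\sh{F}[y]\in h(\V)$ for the image of $y$. A bundle $A$ on $X$ defines a
morphism $\coprod_mBGL_m\to\V$, $V\mapsto A\otimes V$, and we write $w\mapsto A\cdot w$ for the
induced map. Thus $(A\boxtimes\sh{W})[y]=A\cdot w$, where $w$ is the image of $y$ under the
morphism classifying the bundle $\sh{W}$ on $U$. We denote the class of the constant family $A$
simply by $A$.

\begin{lemma}\label{additive}
If $0\to\sh{F}'\to\sh{F}\overset{g}{\to}\sh{F}''\to0$ is an exact sequence of vector bundles on
$X\times U$, then $\sh{F}[y]=\sh{F}'[y]+\sh{F}''[y]$.
\end{lemma}

\begin{proof}
The kernel of $(g,-t):\sh{F}\oplus\sh{F}''\to\sh{F}''$ is a bundle on
$X\times U\times\mathbb{A}^1$. It restricts to $\sh{F}'\oplus\sh{F}''$ at $t=0$ and to $\sh{F}$ at
$t=1$. Both sections $U\to U\times\mathbb{A}^1$ induce the inverse of the bijection
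$h(U\times\mathbb{A}^1)\to h(U)$.
\end{proof}

\begin{proposition}\label{cancel}
Let $r>n$. The map $h(\V_r)\to G_r$ is bijective if $a\leq2(r-n)-2$, and surjective if
$a\leq2(r-n)-1$.
\end{proposition}

\begin{proof}
We first show that every element of $h(\V)$ is a summand of a multiple of $\OO$. Represent it by
$y\in h(U)$, with $U\subset\V$ quasi-compact and open, and let $d$ be adapted to $U$. The
evaluation map $\OO(-d)\boxtimes\pi_*\sh{E}(d)\to\sh{E}$ is surjective. By Lemma \ref{additive},
$y$ is a summand of $\OO(-d)\cdot w$ for some $w$. Every vector bundle on a finite complex is a
summand of a trivial one, so $y$ is a summand of a multiple of $\OO(-d)$. Finally, $\OO(-d)$ is a
subbundle of a trivial bundle, and we apply Lemma \ref{additive} again.

It follows that $G$ arises from $h(\V)$ by inverting $\OO$ alone. So $G_r$ is the direct limit of
$h(\V_r)\to h(\V_{r+1})\to\cdots$, and the claim follows from Theorem \ref{stabilization}.
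\end{proof}

Call a class in $K_0(X)$ \emph{algebraically equivalent to zero} if it lies in the subgroup
generated by the differences $[E]-[E']$, where $E$ and $E'$ are members of a family of vector
bundles over a connected $k$-scheme of finite type. In case (I), Lemma \ref{additive} shows that
$G$ is the quotient of $K_0(X)$ by this subgroup. We obtain:

\begin{theorem}\label{components}
Let $X$ be a projective variety of dimension $n$ and let $r>n$. Then $E\mapsto[E]$ is a bijection
from the deformation classes of vector bundles of rank $r$ to the classes of rank $r$ in $K_0(X)$
modulo algebraic equivalence.
\end{theorem}

\section{The Stack of Vector Bundles on a Toric Variety}\label{toric}

From now on $X$ is a smooth projective toric variety. So is $X\times X$, and its line bundles are
exterior products. By Section \ref{basic} there are line bundles $A_i,B_i$ on $X$ and signs
$\epsilon_i$ such that the structure sheaf of the diagonal satisfies
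\begin{equation}\label{diagonal}
[\OO_{\mathrm{diag}}]=\sum_i\epsilon_i\,[A_i\boxtimes B_i]\quad\text{in }K_0(X\times X).
\end{equation}
Let $R=\mathbb{Z}$ in case (I) and $R=K^0(Y)$ in case (II). By Lemma \ref{additive}, the rule
$[A]\otimes w\mapsto A\cdot w$ defines a homomorphism $\mu:K_0(X)\otimes R\to G$.

\begin{lemma}\label{kuenneth}
The homomorphism $\mu$ is surjective.
\end{lemma}

\begin{proof}
Let $U\subset\V$ be quasi-compact and open, and let $y\in h(U)$. Choose a finite locally free
resolution of $\OO_{\mathrm{diag}}$. Then (\ref{diagonal}) is a consequence of finitely many
short exact sequences whose terms are vector bundles, $\OO_{\mathrm{diag}}$, or syzygies of
$\OO_{\mathrm{diag}}$. All these sheaves $N$ are flat over the first factor. Using the projections
of $X\times X\times U$, put
\[
\Phi(N)=\OO(-m)\otimes\operatorname{pr}_{13*}\big(\operatorname{pr}_{12}^*N\otimes
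\operatorname{pr}_{23}^*\sh{E}(m)\big).
\]
For large $m$ the higher direct images vanish for all these $N$. Then the $\Phi(N)$ are vector
bundles on $X\times U$, and $\Phi$ preserves our exact sequences. We have
$\Phi(\OO_{\mathrm{diag}})=\sh{E}$ and
$\Phi(A_i\boxtimes B_i)=A_i(-m)\boxtimes\pi_*(B_i\otimes\sh{E}(m))$. Lemma \ref{additive} gives
$y=\sh{E}[y]=\sum_i\epsilon_i\,A_i(-m)\cdot w_i$ in $G$ for suitable $w_i$.
\end{proof}

\begin{theorem}\label{toriccomponents}
Let $X$ be a smooth projective toric variety of dimension $n$ over an algebraically closed field,
and let $r>n$. The connected components of $\V_r$ correspond bijectively to the classes of rank
$r$ in $K_0(X)$. In particular, two bundles of rank $r$ are deformation equivalent if and only if
they have the same Chern classes.
\end{theorem}

\begin{proof}
By (\ref{diagonal}), every $\alpha\in K_0(X)$ satisfies
$\alpha=\sum_i\epsilon_i\,\chi(B_i\otimes\alpha)[A_i]$. Euler characteristics are constant in
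connected families, so algebraic equivalence on $K_0(X)$ is trivial, and Theorem \ref{components}
gives the first statement. By Riemann--Roch, the same formula shows that $\alpha$ is determined by
its rank and its Chern classes.
\end{proof}

For example, every bundle of rank greater than $n$ on $\mathbb{P}_n$ with vanishing Chern classes
is deformation equivalent to the trivial bundle.

Now let $k=\mathbb{C}$. The universal bundle gives a map $X\times|\V_r|\to BU(r)$, and hence a map
\[
\tau:|\V_r|\longrightarrow\Map(X,BU(r)).
\]

\begin{theorem}\label{homotopy}
Let $X$ be a smooth complex projective toric variety of dimension $n$, and let $r>n$. Then $\tau$
is $(2r-2n-1)$-connected: for every base point it is bijective on $\pi_i$ for $i\leq2r-2n-2$ and
surjective for $i=2r-2n-1$.
\end{theorem}

\begin{proof}
Put $c=r-n$. The map $BU(r)\to BU$ is $(2r+1)$-connected, so $\Map(X,BU(r))\to\Map(X,BU)$ is
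$(2c+1)$-connected. It therefore suffices to treat the composite $\tau':|\V_r|\to\Map(X,BU)$.

We work in case (II). Pulling back the universal bundle defines a homomorphism
$G\to K^0(X\times Y)$. Its composite with $\mu$ is the exterior product
$K_0(X)\otimes K^0(Y)\to K^0(X\times Y)$, which is an isomorphism by Section \ref{basic} and the
K\"unneth theorem. Since $\mu$ is surjective, $G\cong K^0(X\times Y)$. Thus
$G_r\cong[Y,\Map(X,BU)]$, and Proposition \ref{cancel} shows that
\[
\tau':[Y,|\V_r|]\longrightarrow[Y,\Map(X,BU)]
\]
is bijective for $\dim Y\leq2c-2$ and surjective for $\dim Y\leq2c-1$.

Taking a point for $Y$, we see that $\tau'$ is bijective on $\pi_0$. Now take spheres. A based map
from a sphere which is freely homotopic to a constant map represents the trivial class, so $\tau'$
is injective on $\pi_i$ for $i\leq2c-2$. For $i\leq2c-1$, every class in $\pi_i$ of the target
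lies in the image up to the action of $\pi_1$. This action is trivial, because $\Map(X,BU)$ is a
group-like $H$-space.
\end{proof}

\begin{corollary}
Let $\mathfrak{C}$ be a connected component of $\V_r$, where $r>n$, and let $\sh{E}$ be the
universal bundle. In degrees at most $2r-2n-2$, the ring $H^*(\mathfrak{C},\mathbb{Q})$ agrees
with the polynomial ring on the slant products $\operatorname{ch}_i(\sh{E})/\gamma$, where
$0\leq j\leq n$, $i>j$, and $\gamma$ runs through a basis of $H_{2j}(X,\mathbb{Q})$.
\end{corollary}

\begin{proof}
The Chern character is a rational equivalence from $BU$ to $\prod_{i\geq1}K(\mathbb{Q},2i)$. By
Thom's description of spaces of maps into Eilenberg--MacLane spaces (see \cite[\S2]{AB}), the
rational cohomology of each component of $\Map(X,BU)$ is the stated polynomial ring. The map
$\tau'$ is $(2r-2n-1)$-connected, so it is an isomorphism on cohomology in the given degrees.
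\end{proof}

\begin{remark}
Of the toric structure we have used only a decomposition (\ref{diagonal}), in which the $A_i$ and
$B_i$ may be vector bundles, and the affine paving. So the results of this section also hold for
Grassmannians, quadrics and flag varieties.
\end{remark}

\section{Deformation to Equivariant Vector Bundles}\label{application}

The components of $\V_r$ are not proper, so there is no formal reason for them to contain torus
fixed points. We show that all of them do once the rank is large. Let $\rho$ be the Picard number
of $X$ and $v$ the number of maximal cones of its fan, and put
\[
N=\sum_{j=1}^n2^j\binom{\rho+j-1}{j},\qquad r_0=N(v^2-1).
\]

\begin{theorem}\label{equivariant}
Every vector bundle of rank $r\geq r_0$ on the smooth projective toric variety $X$ is deformation
equivalent to an equivariant vector bundle.
\end{theorem}

\begin{proof}
Since $r_0>n$, it suffices by Theorem \ref{toriccomponents} to represent each class of rank $r$ in
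$K_0(X)$ by an equivariant bundle.

Let $L_1,\dots,L_\rho$ be a basis of the Picard group, and let $I\subset K_0(X)$ be the ideal of
classes of rank zero. We have $I^{n+1}=0$. As $K_0(X)$ is generated by line bundles, the group
$I^j/I^{j+1}$ is generated by the monomials of degree $j$ in the elements $1-[L_i]$. For every
integer $m$,
\[
m\,(1-[L_{i_1}])\cdots(1-[L_{i_j}])\equiv
(1-[L_{i_1}^{m}])(1-[L_{i_2}])\cdots(1-[L_{i_j}])\pmod{I^{j+1}},
\]
and the right hand side is a sum of $2^j$ terms $\pm[L]$, with $L$ a line bundle. Proceeding
through $j=1,\dots,n$, we see that every element of $I$ is a sum of at most $N$ such terms.

A term $[L]$ is the class of an equivariant bundle. For a term $-[L]$, write $L=A\otimes B^{-1}$
with $A$ and $B$ globally generated. By Section \ref{basic} there are exact sequences
\[
0\longrightarrow M_A\longrightarrow\OO^v\longrightarrow A\longrightarrow0,\qquad
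0\longrightarrow M_B\longrightarrow\OO^v\longrightarrow B\longrightarrow0,
\]
which are equivariant for suitable characters on the summands of $\OO^v$. Twisting the first by
$B^{-1}$ and dualizing the second, we obtain
\[
-[L]=[M_A\otimes B^{-1}]+v\,[M_B^\vee]-v^2[\OO].
\]
So modulo $\mathbb{Z}[\OO]$, each term is the class of an equivariant bundle of rank at most
$v^2-1$. Hence every class in $K_0(X)$ is congruent modulo $\mathbb{Z}[\OO]$ to the class of an
equivariant bundle of rank at most $r_0$. Adding copies of $\OO$ raises the rank to $r$.
\end{proof}

\end{document}
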